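\documentclass[12pt]{amsart}
\usepackage{a4wide,mathtools,amssymb,amsthm,hyperref}
\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\og}{\mathrm{OptGeo}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Branching in infinitesimally Minkowskian spaces]{Timelike branching and optimal maps\\ in infinitesimally Minkowskian $TCD(K,N)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lorentzian analogues of the non-branching theorems of Rajala--Sturm and Deng are false: optimal plans can branch in a regular, globally hyperbolic, infinitesimally Minkowskian $TCD(0,3)$-space. We also prove that essential non-branching, together with the existence and uniqueness of optimal maps, does hold once regularity holds at a linear rate.
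\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a spacetime, not necessarily smooth, with time separation $\ell$, and fix $q\in(0,1)$. The Lorentzian Kantorovich problem for two probability measures $\mu_0$ and $\mu_1$ is the maximisation problem
\begin{equation}\label{K}
\sup\int_{X\times X}\ell(x,y)^q\,\dd\sigma(x,y),
\end{equation}
where $\sigma$ ranges over the couplings of $\mu_0$ and $\mu_1$ that move mass to the causal future. The Monge problem asks for a maximiser that is induced by a map.

Problem \eqref{K} goes back to Eckstein and Miller \cite{EM}. On smooth spacetimes McCann \cite{McCann20} obtained optimal maps and characterised timelike Ricci curvature bounds by the convexity of the entropy. Cavalletti and Mondino \cite{CM} used such a convexity to define the timelike curvature dimension condition $TCD(K,N)$ on the Lorentzian length spaces of Kunzinger and S\"amann \cite{KS}. They solved the Monge problem assuming that timelike geodesics do not branch, and Braun \cite{Braun} weakened this assumption to essential non-branching. Non-branching assumptions remain in use in recent work, see for example \cite{Akdemir,Farooqui}. Branching is known to be excluded by lower bounds on the timelike \emph{sectional} curvature \cite{KS}. Under the $TCD(K,N)$-condition, Akdemir \cite{Akdemir} has shown that forward essential non-branching implies the backward one.

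In positive signature the assumption is superfluous once Finsler geometries are ruled out. Infinitesimally Hilbertian $CD(K,N)$-spaces are essentially non-branching by Rajala and Sturm \cite{RS}, and for finite $N$ they are non-branching by Deng \cite{Deng}. The Lorentzian counterpart of infinitesimal Hilbertianity, called infinitesimal Minkowskianity, was introduced by Beran, Braun, Calisti, Gigli, McCann, Ohanyan, Rott and S\"amann \cite{Octet}. To our knowledge it has remained open whether infinitesimally Minkowskian $TCD(K,N)$-spaces are (essentially) non-branching.

We settle this question. The answer is negative, but it becomes positive under a quantitative form of a standard assumption. A spacetime is \emph{regular} if the time separation from a point, or to a point, is strictly monotone along causal curves wherever it is positive. We call it \emph{anti-Lipschitz} if this monotonicity holds locally at a linear rate (Definition \ref{def:reg}).

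\begin{theorem}\label{thm:main}
Let $X$ be an infinitesimally Minkowskian, anti-Lipschitz measured spacetime with the measure contraction property \eqref{MC}; the latter holds in every $TCD(K,N)$-space with $N<\infty$. Then $X$ is essentially non-branching. Moreover, if $\mu_0,\mu_1$ are compactly supported and $\mu_0\ll\m$, then there is at most one $\pi\in\og(\mu_0,\mu_1)$, and it is induced by a map.
\end{theorem}

\begin{theorem}\label{thm:ex}
There is a regular, globally hyperbolic measured spacetime, whose underlying measure space is $\R^3$ with the Lebesgue measure, such that
\begin{enumerate}
\item it is infinitesimally Minkowskian,
\item it satisfies $TCD_q(0,3)$ for every $q\in(0,1)$,
\item it is not essentially non-branching, and there are optimal couplings of absolutely continuous measures that are not induced by maps,
\item it contains a timelike line along which it does not split.
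\end{enumerate}
\end{theorem}

The last item shows that the verbatim Lorentzian analogue of Gigli's splitting theorem \cite{GigliSplit} fails as well. The mechanism behind the example is that infinitesimal Minkowskianity only involves the absolutely continuous part of the derivative of a causal function. We hide a polyhedral Finsler structure in the singular part. The following questions are not answered here.

\begin{question}
Under the assumptions of Theorem \ref{thm:main}, is every timelike geodesic non-branching?
\end{question}

\begin{question}
Is there a strengthening of infinitesimal Minkowskianity that implies essential non-branching and is stable under convergence of $TCD(K,N)$-spaces?
\end{question}

The proof of Theorem \ref{thm:main} builds on the argument by which Schultz \cite{Schultz}, following \cite{Gigli,RS}, constructed optimal maps in very strict $CD(K,\infty)$-spaces. He proves the existence of a map directly, without passing through non-branching. A plan that is not a map contains two transports that start together and end apart. He follows their overlap in time, and reaches a contradiction by combining forward estimates for the two transports with a backward estimate for their sum. We use this scheme for sets, with measure contraction in place of the convexity of the entropy.

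\section{Preliminaries}

By a (globally hyperbolic) \emph{measured spacetime} we mean a proper metric space $(X,d)$ with a Radon measure $\m$ of full support, a closed partial order $\le$, and a function $\ell\colon X^2\to\{-\infty\}\cup[0,\infty)$ with the following properties.
\begin{itemize}
\item $\ell(x,y)\ge0$ if and only if $x\le y$, and $\max\{\ell,0\}$ is continuous.
\item $\ell(x,x)=0$ and $\ell(x,w)+\ell(w,y)\le\ell(x,y)$.
\item For compact $S$ the set $\{w: x\le w\le y\text{ for some }x,y\in S\}$ is compact.
\item If $\ell(x,y)>0$, written $x\ll y$, then there is a geodesic from $x$ to $y$.
\end{itemize}
Here a \emph{geodesic} is always timelike: it is a continuous curve $\gamma\colon[0,1]\to X$ with $\ell(\gamma_r,\gamma_{r'})=(r'-r)L(\gamma)$ for $r\le r'$, where $L(\gamma)\coloneqq\ell(\gamma_0,\gamma_1)>0$. Geodesics carry the supremum metric, and $e_r(\gamma)\coloneqq\gamma_r$.

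\begin{definition}\label{def:reg}
The spacetime is \emph{regular} if for all distinct points $x\le x'$ we have $\ell(o,x')>\ell(o,x)$ when $o\ll x$, and $\ell(x,y)>\ell(x',y)$ when $x'\ll y$. It is \emph{anti-Lipschitz} if for every compact $S$ and $\delta>0$ there is $c>0$ such that, for $o,x,x',y\in S$ with $x\le x'$,
\begin{align*}
\ell(o,x')-\ell(o,x)&\ge c\,d(x,x')\quad\text{if }\ell(o,x)\ge\delta,\\
\ell(x,y)-\ell(x',y)&\ge c\,d(x,x')\quad\text{if }\ell(x',y)\ge\delta.
\end{align*}
\end{definition}

Regularity rules out null pieces in maximising curves of positive length. The second notion is the anti-Lipschitz condition for time functions \cite{CGM}, imposed on distance functions. It holds for instance in the product $\R\times Y$ over any proper geodesic space, where $\ell^2=(\Delta t)^2-d_Y^2$. Indeed, if $(o,x)$ has time difference $T$ and spatial distance $R<T$, and $(x,x')$ has time difference $h$, then $\ell(o,x')^2-\ell(o,x)^2\ge2h(T-R)$.

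\subsection{Optimal mass transportation and geodesics}
Let $x\ll y$ and $\lambda\in(0,1)$. A point $w$ is a \emph{$\lambda$-point} of $(x,y)$ if $\ell(x,w)=\lambda\ell(x,y)$ and $\ell(w,y)=(1-\lambda)\ell(x,y)$. In that case any geodesics from $x$ to $w$ and from $w$ to $y$, concatenated at time $\lambda$, form a geodesic. Put $c_\tau\coloneqq\tau^{1-q}\ell^q$, with $(-\infty)^q\coloneqq-\infty$. By H\"older's inequality
\begin{equation}\label{holder}
c_\lambda(x,w)+c_{1-\lambda}(w,y)\le c_1(x,y),
\end{equation}
and for $x\ll y$ equality holds exactly when $w$ is a $\lambda$-point. Hence two timelike pairs $(x,y)$, $(\tilde x,\tilde y)$ with a common $\lambda$-point satisfy
\begin{equation}\label{cross}
c_1(x,\tilde y)+c_1(\tilde x,y)\ge c_1(x,y)+c_1(\tilde x,\tilde y).
\end{equation}
A set of pairs is \emph{cyclically monotone} if the sum of $c_1$ over finitely many of its pairs cannot be increased by permuting the second entries. In such a set \eqref{cross} is an equality, which gives the following switching property.
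\begin{itemize}
\item[(S)] If two timelike pairs in a cyclically monotone set have a common $\lambda$-point, then it is also a $\lambda$-point of the two crossed pairs, and all four pairs have the same time separation.
\end{itemize}

All marginals in this paper are compactly supported probability measures. We write $\og(\mu_0,\mu_1)$ for the set of probability measures $\pi$ on geodesics such that $(e_0,e_1)_\#\pi$ is a maximiser in \eqref{K}. By measurable selection, every maximiser concentrated on $\{\ell>0\}$ arises in this way. A plan $\pi$ is \emph{induced by a map} if $\gamma$ is $\pi$-almost surely a Borel function of $\gamma_0$. The spacetime is \emph{essentially non-branching} if, for $\mu_0,\mu_1\ll\m$, each $\pi\in\og(\mu_0,\mu_1)$ is concentrated on a set in which no two distinct geodesics agree on a nontrivial interval.

We use two classical facts. An optimal coupling of finite cost, for a lower semicontinuous cost with values in $[0,\infty]$, is concentrated on a Borel set that is cyclically monotone for that cost \cite[Theorem 6.1.4]{AGS}. For a finite continuous cost on a product of compact sets, every cyclically monotone set lies in the contact set of a pair of continuous Kantorovich potentials (the Rockafellar--R\"uschendorf construction, see the proof of the same theorem).

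\subsection{Timelike Ricci curvature bounded from below}
Following \cite{Braun}, the condition $TCD_q(0,N)$ requires that whenever $\mu_0,\mu_1\ll\m$ and $\og(\mu_0,\mu_1)\ne\emptyset$, some $\pi\in\og(\mu_0,\mu_1)$ satisfies
\begin{equation}\label{TCD}
\int\rho_\lambda^{1-1/N'}\dd\m\ge(1-\lambda)\int\rho_0^{1-1/N'}\dd\m+\lambda\int\rho_1^{1-1/N'}\dd\m
\end{equation}
for all $\lambda\in(0,1)$ and $N'\ge N$. Here $\rho_\lambda$ is the density of the absolutely continuous part of $(e_\lambda)_\#\pi$. For general $K$, for the entropic version and for the timelike measure contraction property $TMCP(K,N)$ see \cite{CM,Braun}.

Theorem \ref{thm:main} needs only a weak consequence of these conditions. Denote by $Z_\lambda(B,B')$ the set of $\lambda$-points of pairs in $B\times B'$. We require that for every compact $S$ there is $k>0$ such that, for all $y\in S$, compact $B\subset S$ and $\lambda\in(0,1)$,
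\begin{equation}\label{MC}
\begin{aligned}
\m(Z_\lambda(B,y))&\ge(1-\lambda)^k\,\m(B)&&\text{if }x\ll y\text{ for all }x\in B,\\
\m(Z_{1-\lambda}(y,B))&\ge(1-\lambda)^k\,\m(B)&&\text{if }y\ll x\text{ for all }x\in B.
\end{aligned}
\end{equation}
By Jensen's inequality, $TMCP(K,N)$ in both time directions gives these bounds with the factor $(1-\lambda)^Ne^{-a\lambda}\ge(1-\lambda)^{N+a}$, where $a\ge0$ depends on $K$, $N$ and $\max_{S\times S}\ell$. So does $TCD(K,N)$, applied to $B$ and to balls shrinking to $y$.

\subsection{Infinitesimal Minkowskianity}
We recall the calculus of \cite{Octet}. A Borel function or a curve is \emph{causal} if it is order preserving. A left-continuous causal curve is continuous outside a countable set, and its speed $|\dot\gamma_r|\coloneqq\lim_{h\downarrow0}\ell(\gamma_r,\gamma_{r+h})/h$ exists for almost every $r$. A \emph{test plan} is a probability measure $\pi$ on such curves with $(e_r)_\#\pi\le C\m$ for some $C$ and all $r\in[0,1]$. A Borel function $H\ge0$ is a \emph{weak subslope} of a causal function $f$ if
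\begin{equation}\label{subslope}
\int f(\gamma_1)-f(\gamma_0)\,\dd\pi\ge\iint_0^1H(\gamma_r)|\dot\gamma_r|\,\dd r\,\dd\pi
\end{equation}
for every test plan. As $f\circ\gamma$ is monotone, it suffices that $(f\circ\gamma)'(r)\ge H(\gamma_r)|\dot\gamma_r|$ for almost every $(\gamma,r)$. There is an $\m$-a.e.\ maximal weak subslope $|\dd f|$. It is positively homogeneous and superadditive in $f$.

\begin{definition}
The spacetime is \emph{infinitesimally Minkowskian} if all causal functions $f,g$ satisfy
\begin{equation}\label{par}
2|\dd f|^2+2|\dd(f+g)|^2=|\dd g|^2+|\dd(2f+g)|^2\qquad\m\text{-a.e.}
\end{equation}
\end{definition}

Causal functions may take the values $\pm\infty$, with the convention that $|\dd f|=+\infty$ where they do.

\section{The Main Theorem}

The proofs in \cite{RS,Schultz} use the convexity of the entropy along all reweightings of a plan. In $RCD$-spaces this convexity comes from the heat flow, which we do not have. Measure contraction alone shows that the overlap of two transports decays at most at a bounded rate, and this does not prevent it from vanishing. We will see that infinitesimal Minkowskianity forces all the transports involved to have the same velocity. The estimate can then be localised to the overlap, so that the rate of decay is bounded by a multiple of the overlap itself.

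Throughout the section $X$ is as in Theorem \ref{thm:main}. Let $B_0,B_1$ be compact sets with $\ell\ge\delta>0$ on $B_0\times B_1$, and let $\psi_i\colon B_i\to\R$ be continuous with $\psi_1(y)-\psi_0(o)\ge c_1(o,y)$. We call the set $G$ of all geodesics from $B_0$ to $B_1$ whose endpoints give equality a \emph{calibrated family}. By the anti-Lipschitz property, applied with $o=\gamma_0$ and with $y=\gamma_1$, the curves in $G$ are uniformly Lipschitz. Thus $G$ is compact. By \eqref{holder},
\begin{equation}\label{cal}
\psi_0(o)+c_\lambda(o,x)\le\psi_1(y)-c_{1-\lambda}(x,y)\qquad(o\in B_0,\ x\in X,\ y\in B_1),
\end{equation}
with equality exactly when $(o,x,y)=(\gamma_0,\gamma_\lambda,\gamma_1)$ for some $\gamma\in G$. It follows that if two curves of $G$ meet at a time $\lambda\in(0,1)$, then switching from one to the other at that time gives a curve of $G$, and the two have the same length. So $L$ can be regarded as a continuous function on $e_\lambda(G)$.

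We need two lemmas. The approximation by finitely many targets in the first one is taken from Cavalletti and Huesmann \cite{CH}.

\begin{lemma}\label{plans}
Let $G$ be a calibrated family and $C_r\coloneqq e_r(G)$. There is $k>0$ with the following property. For $\lambda\in[0,1)$ there is a measure $\pi^+$ on $G$, and for $\lambda\in(0,1]$ a measure $\pi^-$ on $G$, such that $(e_\lambda)_\#\pi^\pm=\m|_{C_\lambda}$ and
\[
(e_r)_\#\pi^+\le\Big(\frac{1-\lambda}{1-r}\Big)^k\m\quad(\lambda\le r<1),\qquad
(e_r)_\#\pi^-\le\Big(\frac\lambda r\Big)^k\m\quad(0<r\le\lambda).
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to construct $\pi^+$. Take $k$ from \eqref{MC} for a compact set containing $B_0$, $B_1$ and all points causally between them. Let $r\in(\lambda,1)$ and $\tau\coloneqq(r-\lambda)/(1-\lambda)$. We first claim that for compact $B\subset C_\lambda$ the compact set $B'\coloneqq\{\gamma_r:\gamma\in G,\ \gamma_\lambda\in B\}$ satisfies
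\begin{equation}\label{hall}
\m(B')\ge(1-\tau)^k\,\m(B).
\end{equation}

Let $(y_j)$ be a dense sequence in $B_1$. For $x\in B$ let $T_n(x)$ be the first of the points $y_1,\dots,y_n$ that minimises $\psi_1-c_{1-\lambda}(x,\cdot)$ among them. Suppose that $(x_n,T_n(x_n))\to(x,y)$ along a subsequence, and pick $\gamma\in G$ with $\gamma_\lambda=x$. We compare $T_n(x_n)$ with points $y_j$ close to $\gamma_1$. Since $\ell$ is upper semicontinuous everywhere and continuous at $(x,\gamma_1)$, we get
\[
\psi_1(y)-c_{1-\lambda}(x,y)\le\psi_1(\gamma_1)-c_{1-\lambda}(x,\gamma_1)=\psi_0(\gamma_0)+c_\lambda(\gamma_0,x),
\]
where the last term is omitted if $\lambda=0$. So some curve of $G$ is at $x$ at time $\lambda$ and ends at $y$. In particular $x\ll y$, and every $\tau$-point of $(x,y)$ lies in $B'$.

Let $U$ be a neighbourhood of $B'$. By compactness, for large $n$ all pairs $(x,T_n(x))$ with $x\in B$ are timelike and their $\tau$-points lie in $U$. Two such pairs with different targets have no common $\tau$-point. Otherwise \eqref{cross} would make both targets minimisers for both starting points, contrary to the choice of the first minimiser. Applying \eqref{MC} to compact subsets of the fibres of $T_n$ gives $\m(U)\ge(1-\tau)^k\m(B)$. This proves \eqref{hall}.

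We now use Strassen's theorem \cite{Strassen} in the following form. If $R$ is a compact relation and $\alpha,\beta$ are finite measures with $\alpha(B)\le\beta(R(B))$ for all compact $B$, then some measure on $R$ has first marginal $\alpha$ and second marginal at most $\beta$. Given $\lambda=r_0<\dots<r_n<1$, estimate \eqref{hall} allows us to apply this successively to the relations $(e_{r_i},e_{r_{i+1}})(G)$, starting from $\m|_{C_\lambda}$. Glue the resulting couplings. Since $G$ is closed under switching, the glued measure lives on $(e_{r_0},\dots,e_{r_n})(G)$. It therefore lifts to a measure on $G$ that has the required bounds at the times $r_i$. Take nested partitions with dense union in $[\lambda,1)$, and let $\pi^+$ be a weak limit point of these measures. The bounds hold for $\pi^+$ at a dense set of times, and by continuity at all times.
\end{proof}

\begin{lemma}\label{velocity}
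Let $G$ be a calibrated family, $\lambda\in(0,1)$, and $\varphi\colon X\to\R$ a Lipschitz function. There is a bounded Borel function $V=V_{\lambda,\varphi}$ on $e_\lambda(G)$ with the following property. If $\pi$ is a finite measure on $G$ with $(e_r)_\#\pi\le C\m$ for all $r$ in an interval $[\lambda,\lambda+h_0]$ or $[\lambda-h_0,\lambda]$, then the corresponding one-sided derivative exists and
\[
\frac{\dd}{\dd r}\Big|_{r=\lambda}\int\varphi(\gamma_r)\,\dd\pi=\int V(\gamma_\lambda)\,\dd\pi.
\]
Moreover, $V=0$ almost everywhere on any open set where $\varphi$ is constant.
\end{lemma}

Lemma \ref{velocity} is the only place where \eqref{par} is used. It is proved at the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\mu_0\ll\m$ and that some $\pi\in\og(\mu_0,\mu_1)$ is not induced by a map.

\textbf{Step 1:} We find two transports with a common start and disjoint ends. For some rational $r\in(0,1]$ the coupling $\sigma\coloneqq(e_0,e_r)_\#\pi$ is not induced by a map. By \eqref{holder}, cyclical monotonicity of the pairs $(\gamma_0,\gamma_1)$ implies that of the pairs $(\gamma_0,\gamma_r)$. So $\sigma$ is concentrated on a cyclically monotone set $\Gamma\subset\{\ell>0\}$.

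Let $\{\sigma_x\}$ be the disintegration of $\sigma$ over the first coordinate. For $x$ in a set of positive measure, $\sigma_x$ is not a Dirac mass and is concentrated on $\{y:(x,y)\in\Gamma\}$. For such $x$ we can choose closed balls $U\ni x$, $Y_1$, $Y_2$ from a fixed countable base so that
\[
Y_1\cap Y_2=\emptyset,\qquad\sigma_x(Y_1),\ \sigma_x(Y_2)>0,\qquad\ell>0\ \text{ on }U\times(Y_1\cup Y_2).
\]
One such triple serves all $x$ in a compact set $B_0$ with $\m(B_0)>0$. Put $B_1\coloneqq Y_1\cup Y_2$, take continuous potentials whose contact set contains $\Gamma\cap(B_0\times B_1)$, and let $G^0$ be the associated calibrated family. For $i=1,2$ the set $G^i\coloneqq\{\gamma\in G^0:\gamma_1\in Y_i\}$ is a calibrated family too. Let $k$ be the largest of the three constants given by Lemma \ref{plans}.

Write $C^i_\lambda\coloneqq e_\lambda(G^i)$, so that $C^i_0=B_0$. Define the overlap
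\[
O_\lambda\coloneqq C^1_\lambda\cap C^2_\lambda,\qquad f(\lambda)\coloneqq\m(O_\lambda).
\]
Since $C^0_\lambda=C^1_\lambda\cup C^2_\lambda$, we have
\begin{equation}\label{incl}
\chi_{O_\lambda}=\chi_{C^1_\lambda}+\chi_{C^2_\lambda}-\chi_{C^0_\lambda}.
\end{equation}

\textbf{Step 2:} As in \cite{Gigli,Schultz}, the overlap is positive for small times. Indeed, Lemma \ref{plans} gives $\m(C^i_\lambda)\ge(1-\lambda)^k\m(B_0)$. The curves in $G^0$ are uniformly Lipschitz and $B_0$ is compact, so $\limsup_{\lambda\to0}\m(C^0_\lambda)\le\m(B_0)$. By \eqref{incl}, $f>0$ near $0$. On the other hand $f=0$ near $1$, because $Y_1$ and $Y_2$ are at a positive distance from each other.

\textbf{Step 3:} Let $\varphi\ge0$ be Lipschitz, and put $M_i(r)\coloneqq\int_{C^i_r}\varphi\,\dd\m$ for $i=0,1,2$. For $\lambda\in(0,1)$, Lemma \ref{plans} applied to $G^i$ gives
\begin{align*}
\Big(\frac{1-\lambda}{1-r}\Big)^kM_i(r)&\ge\int\varphi(\gamma_r)\,\dd\pi^+&&(\lambda\le r<1),\\
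\Big(\frac\lambda r\Big)^kM_i(r)&\ge\int\varphi(\gamma_r)\,\dd\pi^-&&(0<r\le\lambda),
\end{align*}
with equality at $r=\lambda$. In particular $M_i(r)\ge M_i(\lambda)-C|r-\lambda|$ for all $r,\lambda$ in a compact subinterval of $(0,1)$. Thus each $M_i$ is locally Lipschitz in $(0,1)$. Taking $\varphi=1$ shows that $f$ is locally Lipschitz as well.

Suppose that the three functions $M_i$ are differentiable at $\lambda$. All six measures $\pi^\pm$ live on $G^0$, so Lemma \ref{velocity} applies to them with one and the same function $V_{\lambda,\varphi}$. Differentiating the two inequalities at $r=\lambda$ yields
\[
\Big|M_i'(\lambda)-\int_{C^i_\lambda}V_{\lambda,\varphi}\,\dd\m\Big|\le\frac{k}{\lambda(1-\lambda)}M_i(\lambda).
\]
By \eqref{incl} we obtain
\begin{equation}\label{local}
\Big|\frac{\dd}{\dd r}\Big|_{r=\lambda}\int_{O_r}\varphi\,\dd\m-\int_{O_\lambda}V_{\lambda,\varphi}\,\dd\m\Big|\le\frac{3k}{\lambda(1-\lambda)}\int\varphi\,\dd\m.
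\end{equation}

\textbf{Step 4:} We localise \eqref{local}. Fix a countable family of Lipschitz functions $\varphi\colon X\to[0,1]$ such that, for every compact set and every open neighbourhood $U$ of it, some member equals $1$ near the compact set and vanishes outside $U$. For almost every $\lambda$, estimate \eqref{local} holds for all members of the family.

Fix such a $\lambda$, an open set $U\supset O_\lambda$ and a corresponding $\varphi$. The set $\{(r,x):x\in O_r\}$ is compact, so $\varphi=1$ on $O_r$ for all $r$ near $\lambda$. Also $V_{\lambda,\varphi}=0$ almost everywhere on $O_\lambda$. Hence the left side of \eqref{local} is $|f'(\lambda)|$, while $\int\varphi\,\dd\m\le\m(U)$. Taking the infimum over $U$, we get
\[
|f'(\lambda)|\le\frac{3k}{\lambda(1-\lambda)}\,f(\lambda)\qquad\text{for a.e. }\lambda\in(0,1).
\]
Since $f$ vanishes near $1$, Gr\"onwall's lemma gives $f=0$ on $(0,1)$. This contradicts Step 2.

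\textbf{Final step:} We have shown that every element of $\og(\mu_0,\mu_1)$ is induced by a map. Applying this to the average of two elements gives uniqueness.

Suppose now that also $\mu_1\ll\m$, and let $\pi\in\og(\mu_0,\mu_1)$. The conclusions of Lemmas \ref{plans} and \ref{velocity} are symmetric under time reversal. So Steps 1--4 show that $\gamma$ is almost surely a function of $\gamma_1$ as well. For $\lambda\in(0,1)$, glue the laws of $\gamma|_{[0,\lambda]}$ and $\gamma|_{[\lambda,1]}$ so that they are conditionally independent given $\gamma_\lambda$. By (S) the glued plan belongs to $\og(\mu_0,\mu_1)$, and so it equals $\pi$. Thus, given $\gamma_\lambda$, the two pieces are independent and each determines the other. Both are therefore determined by $\gamma_\lambda$. It follows that $\pi$ is concentrated on a set on which $e_\lambda$ is injective for every rational $\lambda\in(0,1)$, which proves essential non-branching.
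\end{proof}

The remaining proof is the comparison of horizontal and vertical derivatives of Ambrosio, Gigli and Savar\'e \cite{AGS14}, whose Lorentzian form was developed in \cite{Octet}. The anti-Lipschitz property is what makes every Lipschitz function an admissible perturbation of the potential.

\begin{proof}[Proof of Lemma \ref{velocity}]
Write $C_\lambda\coloneqq e_\lambda(G)$ and define
\[
u(x)\coloneqq\max_{o\in B_0}\big(\psi_0(o)+c_\lambda(o,x)\big).
\]
By \eqref{cal}, for every $\gamma\in G$,
\begin{equation}\label{sandwich}
\psi_0(\gamma_0)+c_\lambda(\gamma_0,\cdot)\le u\le\psi_1(\gamma_1)-c_{1-\lambda}(\cdot,\gamma_1),\quad\text{with equality at }\gamma_\lambda.
\end{equation}
If $x_n\to\gamma_\lambda$ and maximisers $o_n$ for $x_n$ converge to $o$, then $(o,\gamma_\lambda,\gamma_1)$ gives equality in \eqref{cal}, and so $\ell(o,\gamma_\lambda)\ge\lambda\delta$. Hence $C_\lambda$ has a compact neighbourhood $E$ on which all maximisers satisfy $\ell(o,x)\ge\lambda\delta/2$. In particular $u$ is continuous on $E$. For $x\le x'$ in $E$, we use a maximiser for $x$ as a competitor for $x'$. The anti-Lipschitz property then gives $u(x')-u(x)\ge c\,d(x,x')$ with a uniform $c>0$.

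After multiplying $\varphi$ by a positive constant, we may thus assume that $g_\pm\coloneqq u\pm\varphi$ are order preserving on $E$. Extend them to bounded causal functions on $X$ by
\[
x\mapsto\max\big(\{\min\nolimits_E g_\pm\}\cup\{g_\pm(x'):x'\in E,\ x'\le x\}\big).
\]
Outside $E$ redefine $u\coloneqq(g_++g_-)/2$ and $\varphi\coloneqq(g_+-g_-)/2$; this does not affect the claim. Now $u+\epsilon\varphi$ is causal for $|\epsilon|\le1$. For rational such $\epsilon$ put $N_\epsilon\coloneqq|\dd(u+\epsilon\varphi)|$. Almost everywhere, $N_\epsilon$ is non-negative and concave in $\epsilon$.

By \eqref{sandwich} we have, uniformly in $\gamma\in G$ as $r\to\lambda$,
\begin{equation}\label{along}
u(\gamma_r)-u(\gamma_\lambda)=qL^q\,(r-\lambda)+O(|r-\lambda|^2).
\end{equation}
For $x\in C_\lambda$ and $x\le x'\in E$, the first inequality in \eqref{sandwich} also gives
\[
u(x')-u(x)\ge\lambda^{1-q}\big((\lambda L+\ell(x,x'))^q-(\lambda L)^q\big).
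\]
Differentiating along causal curves, we see that $qL^{q-1}\chi_{C_\lambda}$ is a weak subslope of $u$. Thus $N_0\ge qL^{q-1}$ almost everywhere on $C_\lambda$.

Let $\pi\neq0$ be as in the statement. The one-sided difference quotients of $r\mapsto\int\varphi(\gamma_r)\,\dd\pi$ at $\lambda$ are bounded; let $Q$ be any of their limit points. Restricting the curves to $[\lambda,\lambda+h]$, or to $[\lambda-h,\lambda]$, and normalising gives a test plan. We apply \eqref{subslope} to $u+\epsilon\varphi$, divide by $h$ and let $h\to0$. By Lusin's theorem and the bound on $(e_r)_\#\pi$, we have $N_\epsilon(\gamma_r)\to N_\epsilon(\gamma_\lambda)$ in $\pi$-measure. So Fatou's lemma and \eqref{along} give
\begin{equation}\label{hv}
\epsilon Q\ge\int L\,\big(N_\epsilon(\gamma_\lambda)-qL^{q-1}\big)\,\dd\pi.
\end{equation}
For $\epsilon=0$ and the measure $\pi^+$ of Lemma \ref{plans}, this shows that $N_0=qL^{q-1}$ almost everywhere on $C_\lambda$. By concavity and non-negativity, $|N_\epsilon-N_0|\le|\epsilon|N_0$ there, and $N_\epsilon^2$ has one-sided derivatives $a_\pm$ at $\epsilon=0$.

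Identity \eqref{par} for the functions $u+\epsilon\varphi$ and $u-2\epsilon\varphi$ reads
\[
2N_\epsilon^2+8N_{-\epsilon/2}^2=N_{-2\epsilon}^2+9N_0^2 .
\]
Its right derivative at $0$ is $2a_+-4a_-=-2a_-$, so $a_+=a_-$. As $N_0>0$, the function $V\coloneqq L\,\partial_\epsilon N_\epsilon|_{\epsilon=0}$ is defined almost everywhere on $C_\lambda$, and it is bounded. Dividing \eqref{hv} by $\epsilon$ and letting $\epsilon\to0$ from both sides gives $Q=\int V(\gamma_\lambda)\,\dd\pi$, as claimed.

For the last assertion, apply this formula to the restriction of $\pi^+$ to $\{\gamma_\lambda\in B\}$, where $B$ is any compact subset of the open set in question.
\end{proof}

\section{The Counterexample}

The construction combines Busemann's way of producing metrics with straight geodesics by counting crossed lines \cite{Busemann} with Eisenhart's lift of an action to a spacetime \cite{Eisenhart}. We count the lines with a singular measure.

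Fix a continuous, strictly increasing function $F\colon\R\to\R$ with $F(y+1)=F(y)+1$ and $F'=0$ almost everywhere. We write points of $X\coloneqq\R^3$ as $x=(z,s)$ with $z=(t,\xi)$, and let $\m$ be the Lebesgue measure. For $j\in J\coloneqq\mathbb Z\setminus\{0\}$ put
\[
y_j(z)\coloneqq t+\xi/j,\qquad F_j\coloneqq2^{-|j|}F\circ y_j,
\]
and
\[
W\coloneqq\sum_{j\in J}F_j,\qquad A(z,z')\coloneqq\sum_{j\in J}\big(F_j(z)-F_j(z')\big)_+ .
\]
The series converge locally uniformly. For a pair $(x,x')$ we write $\Delta t=t'-t$ and so on, and set $b\coloneqq\Delta s-A(z,z')$. We declare that
\[
x\le x'\iff\Delta t\ge0\text{ and }b\ge0,\qquad\text{and then}\qquad\ell(x,x')\coloneqq\sqrt{\Delta t\cdot b}.
\]

To verify the curvature bound we use the following results of McCann, from \cite{McCann97} for $n=1$ and from \cite{McCann20} for $n=2$.

\begin{lemma}\label{classical}
Let $\sigma$ be a coupling of compactly supported, absolutely continuous measures on $\R^n$. Suppose that either $n=1$ and $\sigma$ is monotone, or $\R^n$ is the Minkowski plane, all pairs in the product of the supports are timelike, and $\sigma$ is concentrated on a cyclically monotone set. Then for each $\lambda\in[0,1]$ the point $a_\lambda\coloneqq(1-\lambda)a_0+\lambda a_1$ determines $(a_0,a_1)$ almost surely, its law has a density $\rho_\lambda$, and
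\begin{equation}\label{pointwise}
\rho_\lambda(a_\lambda)^{-1/n}\ge(1-\lambda)\rho_0(a_0)^{-1/n}+\lambda\rho_1(a_1)^{-1/n}\qquad\sigma\text{-a.e.}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
\textbf{Step 1:} We check that $X$ is a regular measured spacetime. The function $A$ is continuous and non-negative, and it vanishes exactly when $|\Delta\xi|\le\Delta t$. It satisfies $A(z,z'')\le A(z,z')+A(z',z'')$, with equality exactly when $y_j(z')$ lies between $y_j(z)$ and $y_j(z'')$ for every $j$. Thus $\le$ is a closed partial order and $\max\{\ell,0\}$ is continuous. If $x\le x'\le x''$ with $x,x''$ in a compact set, then $t'$, $s'$ and $A(z,z')$ are bounded, and the terms $j=\pm1$ of $A$ bound $\xi'$. This gives global hyperbolicity.

The reverse triangle inequality follows from the triangle inequality for $A$ and the Cauchy--Schwarz inequality. They also give its equality case.
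\begin{itemize}
\item[(E)] If $\ell(x,x')+\ell(x',x'')=\ell(x,x'')>0$, then each $y_j(z')$ lies between $y_j(z)$ and $y_j(z'')$. Moreover the vectors $(\Delta t,b)$ of $(x,x')$ and $(x',x'')$ are $\lambda$ and $1-\lambda$ times that of $(x,x'')$, where $\lambda=\ell(x,x')/\ell(x,x'')$.
\end{itemize}
Suppose that $\lambda=0$ in (E), so that $t'=t$. For all large $|j|$ we have $y_j(z'')>y_j(z)$, and hence $(\xi'-\xi)/j\ge0$. As $j$ can have either sign, $\xi'=\xi$, and then $b=0$ gives $x'=x$. In the same way $\lambda=1$ implies $x'=x''$. This is regularity.

For $x\le x'$ define
\[
P_\lambda(x,x')\coloneqq\big(z_\lambda,\ s+A(z,z_\lambda)+\lambda b\big),\qquad z_\lambda\coloneqq(1-\lambda)z+\lambda z'.
\]
Since $A$ is additive along segments, this is a continuous maximising curve from $x$ to $x'$, and a geodesic if $x\ll x'$.

As the metric we take $d\coloneqq|\Delta t|+|\Delta s|+\sum_j|\Delta F_j|$. It is proper and induces the Euclidean topology. For $x\le x'$ we have $d(x,x')\le\Delta(t+3s+W)$. So continuous causal curves in a compact set have uniformly bounded length and admit Lipschitz parametrisations, as required in \cite{KS,CM}.

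\textbf{Step 2:} We prove that every real-valued causal function $f$ satisfies
\begin{equation}\label{slope}
|\dd f|=2\sqrt{\partial_tf\,\partial_sf}\qquad\m\text{-a.e.}
\end{equation}
For fixed $\xi$, the function $f$ is non-decreasing in $t$ and in $s$. Such a function of two variables is totally differentiable almost everywhere \cite{CC}. Also $\partial_tW=0$ almost everywhere, by Fubini's theorem on the termwise differentiation of series of monotone functions. Hence $\m$-almost every $x$ is \emph{good}, meaning that $f(\cdot,\xi,\cdot)$ is differentiable at $(t,s)$ and $\partial_tW(z)=0$.

Let $x$ be good and $x\le x'$. Put
\[
\omega\coloneqq A((t',\xi),z)=W(t',\xi)-W(t,\xi)=o(\Delta t).
\]
The triangle inequality for $A$ shows that $(t',\xi,s+b-\omega)\le x'$. Since $0\le b\le\Delta s$, it follows that
\begin{align*}
f(x')-f(x)&\ge\partial_tf(x)\,\Delta t+\partial_sf(x)\,b-o(\Delta t+\Delta s)\\
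&\ge2\sqrt{\partial_tf(x)\,\partial_sf(x)}\ \ell(x,x')-o(\Delta t+\Delta s).
\end{align*}
Along a causal curve the coordinates $t$ and $s$ are monotone, so they have finite derivatives almost everywhere. For a test plan, $\gamma_r$ is good for almost every $(\gamma,r)$. Therefore the right side of \eqref{slope} is a weak subslope.

For the converse, let $v=(\alpha,0,\beta)$ with rational $\alpha,\beta>0$. The curves $r\mapsto x+rhv$, with $x$ uniformly distributed in a bounded Borel set of positive measure, form a test plan. As the set is arbitrary, \eqref{subslope} gives, for almost every $x$ and all rational $h>0$,
\[
f(x+hv)-f(x)\ge\sqrt{\alpha\beta}\int_0^h|\dd f|(x+rv)\,\dd r.
\]
Thus $\alpha\,\partial_tf+\beta\,\partial_sf\ge\sqrt{\alpha\beta}\,|\dd f|$ almost everywhere. Optimising over $\alpha,\beta$ proves \eqref{slope}.

If $f$ takes infinite values, the same proof gives \eqref{slope} in the interior of $\{|f|<\infty\}$. The boundary of this set is negligible: it lies in two Lipschitz graphs, because $f$ is monotone with respect to the solid cone $\{|\xi|\le t,\ s\ge0\}$. Since $4\,\partial_tf\,\partial_sf$ is a quadratic form in $f$, identity \eqref{par} holds almost everywhere where both functions are finite. Elsewhere both of its sides are infinite. This proves (1).

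\textbf{Step 3:} Let $\mu_0,\mu_1\ll\m$, and let $\sigma_0$ be a maximiser in \eqref{K} concentrated on $\{\ell>0\}$. We select a special maximiser by a secondary variational problem, as in \cite{AP}. Consider the laws of $(x,\ell(x,x'))$ and of $(x',\ell(x,x'))$ under $\sigma_0$. Couple them optimally for the lower semicontinuous cost
\[
\big((x,L),(x',L')\big)\mapsto\begin{cases}(\xi'-\xi)^2&\text{if }L=L'=\ell(x,x'),\\+\infty&\text{otherwise.}\end{cases}
\]
The minimum is finite, since $\sigma_0$ provides a competitor. Let $\sigma$ be the law of $(x,x')$ under a minimiser. The law of $\ell$ is the same under $\sigma$ and $\sigma_0$. So $\sigma$ is also a maximiser in \eqref{K} concentrated on $\{\ell>0\}$. By the two optimality properties, it is concentrated on a cyclically monotone Borel set $\Gamma\subset\{\ell>0\}$ that satisfies the following.
\begin{itemize}
\item[(M)] If $(x,x'),(\tilde x,\tilde x')\in\Gamma$ and the two crossed pairs all have the same time separation, then $(\xi-\tilde\xi)(\xi'-\tilde\xi')\ge0$.
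\end{itemize}

We claim that $P_\lambda$ is injective on $\Gamma$ for $\lambda\in(0,1)$. Suppose that $P_\lambda(x,x')=P_\lambda(\tilde x,\tilde x')$. By (S), this point is a $\lambda$-point of all four pairs, and the four time separations agree. By (E) we get $t=\tilde t$ and $t'=\tilde t'$, and so the two pairs have the same $b$. Next, $(1-\lambda)(\xi-\tilde\xi)+\lambda(\xi'-\tilde\xi')=0$ and (M) give $\xi=\tilde\xi$ and $\xi'=\tilde\xi'$. The last coordinate of $P_\lambda$ now gives $s=\tilde s$, and the equality of the numbers $b$ gives $s'=\tilde s'$.

\textbf{Step 4:} We show that $(P_\lambda)_\#\sigma$ has a density $\rho_\lambda$ and that
\begin{equation}\label{three}
\rho_\lambda(P_\lambda(x,x'))^{-1/3}\ge(1-\lambda)\rho_0(x)^{-1/3}+\lambda\rho_1(x')^{-1/3}\qquad\sigma\text{-a.e.}
\end{equation}
It is enough to prove this for the restrictions of $\sigma$ to the pieces of a countable Borel partition of $\Gamma$. Indeed, by Step 3 the images of the pieces under $P_\lambda$ are disjoint, while the densities of their marginals are at most $\rho_0$ and $\rho_1$.

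Call $\Delta\xi/\Delta t$ the slope of a timelike pair. The sign of $\Delta y_j$ depends only on the slope and changes only at the slope $-j$. For a component $I$ of $\R\setminus J$, let $W_I$ be the sum of those $F_j$ for which $\Delta y_j<0$ at slopes in $I$. For pairs with slope in $\overline I$ we have $A(z,z')=W_I(z)-W_I(z')$. Put
\[
\hat s\coloneqq s+W_I(z).
\]
The shear $(z,s)\mapsto(z,\hat s)$ preserves the Lebesgue measure. For pairs with slope in $\overline I$ we have $\ell=\sqrt{\Delta t\,\Delta\hat s}$, and $P_\lambda$ is the affine interpolation in the coordinates $(t,\xi,\hat s)$.

We partition $\Gamma$ into countably many Borel pieces, each contained in a product $U\times U'\subset\{\ell>0\}$ of closed balls and each of one of the following two types.

(a) All pairs in $U\times U'$ have their slopes in one open interval $I$. Then $\ell$ depends on $U\times U'$ only through the coordinates $a=(t,\hat s)$. The projection of the piece to these coordinates is cyclically monotone in the Minkowski plane. So Lemma \ref{classical} applies with $n=2$ to the law of $(a,a')$. Conditionally on $(a,a')$, the law of $(\xi,\xi')$ is monotone by (M). Its marginals are absolutely continuous, since each of $a$ and $a'$ determines the pair $(a,a')$. So Lemma \ref{classical} applies to it with $n=1$.

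(b) All pairs in the piece have the same slope $-j\in J$. Choose $I$ with $-j\in\overline I$ and use the coordinates $(y_j,t,\hat s)$, in which $\m$ is a constant multiple of the Lebesgue measure. The coordinate $y_j$ is preserved by the transport, so its law satisfies \eqref{pointwise} with $n=1$ trivially. Pairs obtained by permuting endpoints within a level set of $y_j$ again have slope $-j$. So Lemma \ref{classical} applies with $n=2$ to the conditional couplings given $y_j$.

In both cases the density at time $\lambda$ is the product of a marginal density and a conditional density. One factor satisfies \eqref{pointwise} with $n=2$ and the other with $n=1$. The function $(\alpha,\beta)\mapsto\alpha^{2/3}\beta^{1/3}$ is increasing and concave, so \eqref{three} follows.

The image of $\sigma$ under $(x,x')\mapsto P_\cdot(x,x')$ belongs to $\og(\mu_0,\mu_1)$. Applying the concave function $r\mapsto r^{3/N'}$ to \eqref{three} and integrating with respect to $\sigma$ gives \eqref{TCD}. This proves (2). (Taking logarithms in \eqref{three} and using Jensen's inequality gives the corresponding entropic inequality as well.)

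\textbf{Final step:} Let $\mu_0$ be the uniform measure on $[0,1]^3$ and $\mu_1$ its translate by $(4,0,4)$. On the product of the supports $A=0$, so $\ell^q=(\Delta t\,\Delta s)^{q/2}$ there. This is a concave function of $(\Delta t,\Delta s)$. By Jensen's inequality, every coupling with $\Delta t=\Delta s=4$ is optimal. One of them makes $\xi'$ independent of $x$, and it is not induced by a map.

Let $\theta\colon[0,1]\to\R$ be $1$-Lipschitz, not identically zero, and zero outside $[\frac13,\frac23]$. For $x\in[0,1]^3$ both curves
\[
\gamma^{x,\pm}_\lambda\coloneqq x+(4\lambda,\pm\theta(\lambda),4\lambda)
\]
are geodesics, since $A$ vanishes along them. They are distinct and agree on $[0,\frac13]$ and on $[\frac23,1]$. Choosing $x$ according to $\mu_0$ and the sign by a fair coin defines a plan in $\og(\mu_0,\mu_1)$. Any set on which this plan is concentrated contains both curves for almost every $x$. This proves (3).

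Finally, $\eta_r\coloneqq(r,0,r)$ is a timelike line: $\ell(\eta_r,\eta_{r'})=r'-r$ for all real $r\le r'$. The point $x=(0,1,0)$ satisfies $\ell(x,\eta_r)=r$ for all $r\ge1$. Suppose that an $\ell$-preserving bijection from $X$ onto a Lorentzian product $\R\times Y$ sent $\eta_r$ to $(r,y_0)$ and $x$ to $(\tau,y)$. Then $(r-\tau)^2-d_Y(y,y_0)^2=r^2$ for all $r\ge1$. This forces $\tau=0$ and $y=y_0$, that is $x=\eta_0$, a contradiction. This proves (4).
\end{proof}

\end{document}
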